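# Likelihood Inference for Latent Non-Gaussian Fields from a Single Realisation

Claude

*Autonomous unpublished manuscript*

**Abstract**

We consider noisy measurements of a latent process in time or space, observed once over a growing region. Such models are commonly fitted by maximum likelihood. Outside the Gaussian case, the standard asymptotic theory requires the latent process to lose its memory *conditionally on the data*, a property that is rarely verifiable and can fail in two dimensions. We prove that the exact likelihood is locally asymptotically normal without it, in any dimension. Apart from smoothness and unconditional mixing, we assume that the noise can be deconvolved and that the noiseless model has no hidden symmetry. Neither assumption can be dropped, and the second holds at every parameter value of every linear model driven by Lévy noise. Under moment and identifiability conditions, the maximum likelihood estimator is asymptotically Normal and efficient, the observed information is consistent, and likelihood ratio tests have their classical limits, including on the boundary. We verify all the conditions, at every parameter value, for Matérn fields driven by Normal-inverse Gaussian noise and measured with Normal or Normal-inverse Gaussian errors. For the discretised model, this gives a separate test of Gaussianity for each stochastic component.

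## 1 Introduction

This paper studies likelihood-based inference when the outcomes $Y_i$ are noisy measurements of a *latent process* of which only one realisation is available. The process may evolve in time, as for a patient under long-term monitoring, or in space, as in geostatistics. A leading example is

$$
Y_i=z_i^\top\beta+W(t_i)+\sigma Z_i,\qquad(\kappa^2-\nabla^2)^{\alpha/2}W=\tau\dot L,\tag{1}
$$

where the $t_i\in\mathbb R^d$ are measurement times or locations, the $z_i$ are covariates, the $Z_i$ are independent errors and $\dot L$ is Lévy noise.

Asar et al. (2018) used models of this kind with $d=1$, together with subject-level random effects, to analyse repeated measurement data. They allowed each stochastic component its own Normal-inverse Gaussian (NIG) distribution, maximised the likelihood by a stochastic gradient method, and computed standard errors from the identity of Louis (1982). They also proposed using the likelihood to decide which components can be treated as Gaussian.

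With many independent subjects and short follow-up, these procedures fall within the classical theory for independent observations. Without replication they do not. The observed information then involves the conditional variance of the complete-data score given *all* of the data. The conditional law of $W$ is a high-dimensional distribution that need not be log-concave, and it is not clear that this variance should stabilise.

We show that it does. Our central result, Theorem 1, states that the complete-data score is asymptotically Normal given the data, with a non-random variance. The classical likelihood theory then follows (Theorems 2 and 3). For the NIG version of (1) it holds at every parameter value, with no restriction on the signal-to-noise ratio or on the departure from Gaussianity (Theorem 4). It matters that no parameter value is excluded, because null hypotheses such as symmetry or Gaussianity are lower-dimensional subsets of the parameter space, and in other latent models the theory does fail at isolated points.

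The proof does not estimate conditional correlations. Instead, we replace about $\sqrt N$ of the $N$ outcomes at random, using a rule that looks only at the data. This yields a differential equation for the conditional Laplace transform of the score, whose solution is Gaussian.

In Section 2 we review earlier work. Section 3 defines the class of models, and Section 4 states and proves the general results. Section 5 gives two case-studies: the model (1), and a model in which the conclusions fail. Section 6 discusses limitations. The appendices verify conditions for particular distributions.

## 2 Literature review

### 2.1 Gaussian and hidden Markov models

For Gaussian fields the likelihood is explicit, and increasing-domain theory goes back to Mardia and Marshall (1984). Le Cam and Yang (1988) studied the preservation of local asymptotic normality when independent observations are individually coarsened.

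For hidden Markov chains, local asymptotic normality is due to Bickel and Ritov (1996), and asymptotic normality of the maximum likelihood estimator to Bickel, Ritov and Rydén (1998). Extensions include Jensen and Petersen (1999), Douc, Moulines and Rydén (2004), Weibel (2024) for trees, and Cheng (2026) for switching diffusions. These proofs rest on conditional forgetting of the hidden state.

For hidden Markov fields on $\mathbb Z^d$, Comets and Gidas (1992) proved consistency irrespective of phase transitions. Rebeschini and van Handel (2015) showed that conditional forgetting can fail in the plane even when the latent variables are independent and every observation is noisy. Their example extends one of Blackwell (1957), and they identified symmetry as the natural obstruction.

### 2.2 Non-Gaussian latent fields

The spatial models in (1) were developed by Bolin (2014) and Wallin and Bolin (2015). Bolin et al. (2026) give a unified framework, and Awadelkarim et al. (2026) prove geometric ergodicity of the associated Gibbs samplers for a fixed data-set. Limit theory for related fields concerns sample moments (Berger, 2019), variogram fitting (Klüppelberg and Pham, 2019) or a Gaussian working likelihood (Bachoc et al., 2019). We have found no published limit distribution for the exact maximum likelihood estimator in the non-Gaussian model (1) with $d\ge2$.

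Several of our tools are borrowed. Mixing relative to a factor comes from ergodic theory (Furstenberg, 1977). The use of two conditionally independent copies in Lemma 1 follows Diaconis and Freedman (1984). Sparse random modification is known in percolation as *sprinkling* (Ajtai, Komlós and Szemerédi, 1982), and the identity it gives here is of the type introduced by Stein (1972). The passage from likelihood ratios to estimators follows the scheme of Ibragimov and Has'minskii (1981).

## 3 A general class of latent-field models

### 3.1 Hierarchical representation

Let $\omega$ collect the design and the noise that drives the latent process. It takes values in a standard probability space with measure-preserving shifts $T_i$, $i\in\mathbb Z^d$. Its law does not depend on the parameter, so the representation is *non-centred* (Papaspiliopoulos, Roberts and Sköld, 2007). For a function $u$ of $\omega$ and the outcomes, $u_i$ denotes its translate by $i$.

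The parameter $\theta$ lies in a compact rectangle $\Theta\subset\mathbb R^p$ with non-empty interior. Given $\omega$, the outcomes $Y_i$ are independent with strictly positive densities $p_\theta(y\mid T_i\omega)$. The reference measure $\lambda$ is Lebesgue measure on a Euclidean space or counting measure on a countable set.

We observe $D_i=(a_i,Y_i)$ for $i\in\Lambda_n=\{1,\dots,n\}^d$, where $a_i=a(T_i\omega)$ is a design variable with values in a standard Borel space. Write $N=n^d$, and let $\mathcal D_n$ be the $\sigma$-field of the data. The likelihood is

$$
L_n(\theta)=\mathrm E\Big[\prod_{i\in\Lambda_n}p_\theta(y_i\mid T_i\omega)\,\Big|\,a_{\Lambda_n}\Big]_{y=Y}.
$$

Fix any $\theta_0\in\Theta$. Probabilities without a subscript refer to $\theta_0$. We suppose that

$$
p_{\theta_0}(y\mid\omega)=f(y\mid X(\omega)),
$$

where the *predictor* $X$ takes values in a closed subset $\mathsf X$ of a Euclidean space, and $f$ is continuous and strictly positive. In (1), $X_i=z_i^\top\beta+W(t_i)$ at the true parameter. Our first condition concerns only unconditional dependence.

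**(A1)** For bounded $u(\omega)$ and $v(\omega)$, $\mathrm{Cov}(u,v_i)\to0$ as $|i|\to\infty$. Also, for some $q>d$,

$$
|\mathrm{Cov}(G,G')|\le C(|A|+|A'|)\,\mathrm{dist}(A,A')^{-q}\tag{2}
$$

whenever $A,A'$ are disjoint finite sets and $G,G'$ are functions of $D_A,D_{A'}$ bounded by one.

### 3.2 Noise

For a bounded measurable function $c$, put $\bar c(x)=\int c(y)f(y\mid x)\,\lambda(dy)$. For a compact set $K$ of outcomes, put $w_K(x)=\min_{y\in K}f(y\mid x)^{1/2}$. Let $C_0(\mathsf X)$ denote the continuous functions that vanish at infinity.

**(A2)** There are compact sets $K$ increasing to the outcome space, each with the following property: those functions $\bar c/w_K$, with $c\ge0$ bounded, that belong to $C_0(\mathsf X)$ span a dense subspace of $C_0(\mathsf X)$.

If $\mathsf X$ is compact, the Hahn–Banach theorem shows that (A2) is equivalent to identifiability of mixtures of $f$. Otherwise it also restricts the tails. It is preserved under products, so it extends to vector outcomes.

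**Proposition 1.** *Condition (A2) holds for additive noise with a Normal distribution, a symmetric NIG distribution, or a $t$ distribution with more than one degree of freedom. It also holds for Poisson outcomes whose mean is an increasing homeomorphism from $x\in\mathbb R$ onto $(0,\infty)$.*

The proof is in Appendix A.

### 3.3 Stochastic process

Let $\mathcal X=\sigma(a_i,X_i:i\in\mathbb Z^d)$, the information in the noiseless model.

**(A3)** For bounded $u(\omega)$ and $v(\omega)$, $\mathrm{Cov}(u,v_i\mid\mathcal X)\to0$ in probability as $|i|\to\infty$.

This is what we mean by the absence of a hidden symmetry. It fails, for example, if $\mathcal X$ determines the driving noise only up to a global sign. It holds trivially if $\mathcal X$ determines $\omega$. For linear models no such invertibility is needed.

**Proposition 2.** *Let $\omega=(a,\zeta)$, where the design field $a$ is independent of $\zeta$. Condition (A3) holds in each of the following cases.*

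*(i) $\zeta=(\xi_j)$ is an independent, identically distributed family with a strictly positive density whose characteristic function has no zeros, and $X_i=m_i(a)+\sum_jg_{ij}(a)\xi_j$.*

*(ii) $\zeta$ consists of a Gaussian white noise on $\mathbb R^d$ and an independent homogeneous marked Poisson process, either of which may be absent. Each $X_i$ is a function of $a$ plus stochastic integrals against $\zeta$ with integrands determined by $a$.*

*Proof.* We perturb $\zeta$ by adding an independent $\zeta'$ supported in a bounded region. Let $\mathcal E(\zeta)$ be the density of the law of $\zeta+\zeta'$ relative to that of $\zeta$. We first check that such densities span a dense subspace of $L^1(\zeta)$.

In case (i), take $\zeta'$ deterministic. The claim is then the theorem of Wiener (1932): the translates of an integrable function whose Fourier transform has no zeros span a dense subspace of $L^1$.

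In case (ii), shift the white noise $\mathcal W$ by a square-integrable function $\varphi$. To the Poisson process $\mathcal N$ add independent Poisson points, so as to multiply its intensity by $r_l\ge1$ on finitely many disjoint sets $A_l$ of finite intensity. Then $\mathcal E$ is proportional to $e^{\mathcal W(\varphi)}\prod_lr_l^{\mathcal N(A_l)}$. By uniqueness of Laplace transforms, a bounded variable orthogonal to all of these is zero, which proves the claim.

It therefore suffices to show that $\mathrm E[u\,\mathcal E_i\mid\mathcal X]\to0$ in $L^1$ whenever $|u|\le1$ and $\mathrm E[u\mid\mathcal X]=0$. Bounded factors depending on $a$ can be ignored, since they are $\mathcal X$-measurable.

Choose $u^0$, depending only on $a$ and on $\zeta$ in a bounded region, with $|u^0|\le1$ and $\|u-u^0\|_1\le\varepsilon$. By linearity, the translated perturbation changes the field $X$ to $X+X'$, where $X'$ is a function of $(a,\zeta')$. For large $|i|$ it leaves $u^0$ unchanged. Hence, for any function $G$ of the whole fields with $|G|\le1$,

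$$
\big|\mathrm E[u^0G(a,X)\mathcal E_i]\big|=\big|\mathrm E[u^0G(a,X+X')]\big|\le\varepsilon,
$$

because $\mathrm E[uG(a,X+X')]=0$. Finally, $\mathrm E[|u-u^0|\mathcal E_i]\le r\varepsilon+2\mathrm E[\mathcal E;\mathcal E>r]$. Let $\varepsilon\to0$ and then $r\to\infty$. ∎

## 4 Likelihood-based inference

### 4.1 The conditional distribution of the score

We write $\imath$ for the imaginary unit.

**Theorem 1.** *Assume (A1)–(A3). Let $s(\omega,Y_0)$ be a square-integrable random vector with $\mathrm E[s\mid\omega]=0$, and put*

$$
J=\mathrm E[ss^\top],\qquad S_n=N^{-1/2}\sum_{i\in\Lambda_n}s_i,\qquad\Delta_n=\mathrm E[S_n\mid\mathcal D_n].
$$

*Then $\mathrm{Var}(\Delta_n)$ converges to a matrix $I$, $\Delta_n\Rightarrow\mathrm N(0,I)$, and for every $t$,*

$$
\mathrm E\big[e^{\imath t^\top(S_n-\Delta_n)}\,\big|\,\mathcal D_n\big]\to e^{-t^\top(J-I)t/2}\quad\text{in probability.}
$$

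The proof occupies Sections 4.1–4.3. We use the following standard fact throughout. Suppose that the translates of a square-integrable vector $u$ are independent and centred, given an ergodic configuration. Then their normalised sums over cubes converge to $\mathrm N(0,\mathrm E[uu^\top])$, by the ergodic theorem and the conditional Lindeberg theorem. The largest normalised term tends to zero in probability. The squared sums are uniformly integrable, since second moments also converge.

Call an $L^2$-bounded sequence of real variables $U_n$ *conditionally Normal* if, for some $v\ge0$ and all real $t$,

$$
\mathrm E\big[\exp\{\imath t(U_n-\mathrm E[U_n\mid\mathcal D_n])\}\,\big|\,\mathcal D_n\big]\to e^{-vt^2/2}\quad\text{in }L^1.
$$

Changing $U_n$ by $\varepsilon$ in $L^2$ changes the left side by at most $|t|\varepsilon$ in $L^1$, and $v\le\liminf\|U_n\|_2^2$. The property is therefore closed under approximation in the seminorm $\limsup_n\|\cdot\|_2$.

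For a block $B=\{1,\dots,b\}^d$, let $\mathcal J_n=\{j:B+bj\subset\Lambda_n\}$ and $M=|\mathcal J_n|$. Define

$$
\Sigma_n(u)=M^{-1/2}\sum_{j\in\mathcal J_n}u_{bj},\qquad
\mathcal H_b=\{u\in L^2(a_B,X_B,Y_B):\mathrm E[u\mid\omega]=0\}.
$$

For $u\in\mathcal H_b$, conditional independence gives $\|\Sigma_n(u)\|_2=\|u\|_2$. By (A1), the shifts by $b\mathbb Z^d$ are ergodic.

**Lemma 1.** *If $\Sigma_n(u)$ is conditionally Normal for every $b$ and every $u\in\mathcal H_b$, then so is $S_n$ for every scalar $s$ as in Theorem 1.*

*Proof.* The field $Y$ is independent of $\omega$ given $\mathcal X$. Hence $\tilde s=\mathrm E[s\mid\mathcal X,Y]$ equals $\mathrm E[s\mid\mathcal X,Y_0]$, and it is centred given $\omega$. Put

$$
u^{(b)}=b^{-d/2}\sum_{i\in B}\mathrm E[s_i\mid a_B,X_B,Y_i]\in\mathcal H_b.
$$

Terms belonging to different sites are orthogonal, so

$$
\lim_n\Big\|N^{-1/2}\sum_{i\in\Lambda_n}\tilde s_i-\Sigma_n(u^{(b)})\Big\|_2^2
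=b^{-d}\sum_{i\in B}\big\|\tilde s-\mathrm E[s\mid a_{B-i},X_{B-i},Y_0]\big\|_2^2.
$$

This tends to zero as $b\to\infty$, by martingale convergence. Thus the normalised sum of the $\tilde s_i$ is conditionally Normal.

Now let $r=s-\tilde s$, and let $U_n$ be the normalised sum of the $r_i$. Let $\omega'$ be a conditionally independent copy of $\omega$ given $(\mathcal X,Y)$. For bounded $u,u',v,v'$,

$$
\mathrm E[u(\omega)u'(\omega')v_i(\omega)v_i'(\omega')]=\mathrm E\big[\mathrm E[uv_i\mid\mathcal X]\,\mathrm E[u'v_i'\mid\mathcal X]\big].
$$

Applying (A3) and then (A1) to the right side shows that the pair $(\omega,\omega')$ is mixing, hence ergodic.

Given this pair, the vectors $(r(T_i\omega,Y_i),r(T_i\omega',Y_i))$ are independent and centred. Their two coordinates are unconditionally uncorrelated, because $\mathrm E[r\mid\mathcal X,Y]=0$. The two copies of $U_n$ are therefore asymptotically independent $\mathrm N(0,v_0)$ variables, where $v_0=\mathrm E[r^2]$.

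It follows that $\phi_n=\mathrm E[e^{\imath tU_n}\mid\mathcal X,Y]$ satisfies $\mathrm E\phi_n\to e^{-v_0t^2/2}$ and $\mathrm E|\phi_n|^2\to e^{-v_0t^2}$. So $\phi_n\to e^{-v_0t^2/2}$ in $L^2$. The data and the $\tilde s_i$ are functions of $(\mathcal X,Y)$, and $\mathrm E[U_n\mid\mathcal D_n]=0$. Conditioning first on $(\mathcal X,Y)$ and then on $\mathcal D_n$ completes the proof. ∎

We next describe a convenient spanning set for $\mathcal H_b$. Write $f_B$ and $w_B$ for the products of $f$ and $w_K$ over $B$, and define $\bar c$ for functions of $y_B$ using $f_B$. An *elementary score* is a variable

$$
e=\psi(a_B)\left\{\frac{g(Y_B)\,\bar c(X_B)}{f_B(Y_B\mid X_B)}-c(Y_B)\right\}.\tag{3}
$$

Here $\psi$ and $c$ are bounded and non-negative, $g$ is a bounded probability density supported in $K^B$ for one of the sets $K$ in (A2), and $\bar c/w_B$ is bounded. Since $f_B\ge w_B^2$ on $K^B$,

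$$
\mathrm E[e\mid\omega]=0,\qquad\mathrm E[e^2\mid\omega]\le C.\tag{4}
$$

The reason for this definition is as follows. Suppose that, with probability $\delta\psi(a_B)c(Y_B)$, we replace $Y_B$ by an independent draw from $g$. Then its conditional density given $\omega$ changes from $f_B$ to $f_B(1+\delta e)$. Thus $e$ is the score of a perturbation that can be carried out using the data alone.

**Lemma 2.** *The elementary scores span a dense subspace of $\mathcal H_b$.*

*Proof.* Let $u\in\mathcal H_b$ be orthogonal to all of them. For bounded densities $g,g'$ on $K^B$, put

$$
H(a,x)=\int u(a,x,y)\{g(y)-g'(y)\}\,\lambda^B(dy).
$$

By Cauchy–Schwarz, $\mathrm E[|H|w_B]\le C\|u\|_2$. Subtracting the orthogonality relations for $g$ and $g'$ gives $\mathrm E[\psi H\bar c]=0$.

Take $c$ to be a product of single-site functions from (A2). The corresponding functions $\bar c/w_B$ span a dense subspace of $C_0(\mathsf X^B)$, so the finite signed measure $\mathrm E[\psi Hw_B;X_B\in dx]$ vanishes. As $\psi$ is arbitrary, $H=0$ almost surely.

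Now let $g,g'$ run through the normalised indicators of a countable generating algebra, and let $K$ increase. Almost surely, $u(a_B,X_B,\cdot)$ is constant almost everywhere. The constant is $\mathrm E[u\mid\omega]=0$. ∎

### 4.2 Locality of the observed score

A *local statistic* is a bounded function of finitely many $D_i$. The next lemma expresses the approximate superadditivity of information over well-separated regions.

**Lemma 3.** *Let $u\in\mathcal H_b$ and $m_n=\mathrm E[\Sigma_n(u)\mid\mathcal D_n]$. For each $\varepsilon>0$ there is a centred local statistic $F$ with $\limsup_n\|m_n-\Sigma_n(F)\|_2\le\varepsilon$.*

*Proof.* For a centred local statistic $F$, put

$$
\mathsf b(F)=\sum_{j\in\mathbb Z^d}\mathrm E[Fu_{bj}],\qquad\mathsf v(F)=\sum_{j\in\mathbb Z^d}\mathrm E[FF_{bj}].
$$

A term of the first sum vanishes unless $B+bj$ meets the sites on which $F$ depends. The second sum converges absolutely by (2). Only $o(M)$ terms of $\Sigma_n(F)$ involve sites outside $\Lambda_n$, and they are negligible in $L^2$. Hence

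$$
\|m_n-\Sigma_n(F)\|_2^2=\|m_n\|_2^2-\{2\mathsf b(F)-\mathsf v(F)\}+o(1).
$$

It suffices to prove that $\sup_F\{2\mathsf b(F)-\mathsf v(F)\}\ge\limsup_n\|m_n\|_2^2$.

Fix $\delta>0$. The $m_n^2$ are uniformly integrable. By truncating and centring $m_n$, we obtain centred $\mathcal D_n$-measurable variables $G=G^{(n)}$, bounded uniformly in $n$, with $\|G-m_n\|_2\le\delta$. Put $l=\lceil(1+\delta)n/b\rceil$. By (2),

$$
\sum_{j\ne0}|\mathrm E[GG_{blj}]|\le Cn^d\sum_{j\ne0}(\delta n|j|)^{-q}\to0.
$$

The quantity $\mathsf v(G)$ is the limiting variance of normalised sums of the $G_{bj}$. Split such a sum according to the $l^d$ residue classes of $j$ modulo $l$. Minkowski's inequality gives

$$
\mathsf v(G)\le l^d\{\|G\|_2^2+o(1)\}.
$$

Only $o(M)$ blocks meet $\Lambda_n$ without lying inside it, and the $u_{bj}$ are orthogonal. So $\mathsf b(G)=M^{1/2}\{\mathrm E[Gm_n]+o(1)\}$. For $F=M^{1/2}l^{-d}G$ we obtain

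$$
2\mathsf b(F)-\mathsf v(F)\ge Ml^{-d}\{2\mathrm E[Gm_n]-\|G\|_2^2+o(1)\}\ge Ml^{-d}\{\|m_n\|_2^2-\delta^2+o(1)\}.
$$

Since $Ml^{-d}\to(1+\delta)^{-d}$ and $\delta$ is arbitrary, the result follows. ∎

### 4.3 Sprinkling

Lemma 3 controls only the conditional mean. Sprinkling extends this control to the whole conditional distribution.

Let $e=(e^1,\dots,e^k)^\top$ be a vector of elementary scores. For $t\in[0,\infty)^k$, put

$$
\Sigma_n=\Sigma_n(e),\qquad R_n=\Sigma_n-\mathrm E[\Sigma_n\mid\mathcal D_n],\qquad\rho_n=\prod_{j\in\mathcal J_n}(1+M^{-1/2}t^\top e_{bj}).
$$

By (4), $\mathrm E[\rho_n^2]\le\exp(C|t|^2)$.

**Lemma 4.** *$\mathrm{Var}(R_n)$ converges to a matrix $V$, and for each $t\in[0,\infty)^k$,*

$$
\mathrm E[(R_n-Vt)\rho_n\mid\mathcal D_n]\to0\quad\text{in }L^1.\tag{5}
$$

*Proof.* Let $(\psi^l,c^l,g^l)$ define $e^l$. Construct $Y^*$ from $Y$ as follows, independently over the blocks in $\mathcal J_n$. With probability $M^{-1/2}t_l\psi^lc^l$, evaluated on the block, replace its outcomes by a draw from $g^l$, for $l=1,\dots,k$. Otherwise leave them unchanged. For large $n$ these probabilities sum to less than one. The law of $(\omega,Y^*)$ has density $\rho_n$ relative to that of $(\omega,Y)$.

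A star will denote evaluation at $Y^*$. Let $G$ be $\mathcal D_n$-measurable with $|G|\le1$. Then $G^*$ is a function of the original data and independent randomisation, so

$$
\mathrm E[G^*R_n]=0.\tag{6}
$$

Fix $\varepsilon>0$. Approximate the coordinates of $e$ by bounded elements of $\mathcal H_b$, and subtract the local statistics supplied by Lemma 3. This gives a bounded vector $v$, depending on $\omega$ and finitely many outcomes, with

$$
\limsup_n\|R_n-\Sigma_n(v)\|_2\le\varepsilon.\tag{7}
$$

Put $V_\varepsilon=\sum_j\mathrm E[ve_{bj}^\top]$. This is a finite sum, equal to $\lim_n\mathrm E[\Sigma_n(v)\Sigma_n^\top]$. Since $\mathrm{Var}(R_n)=\mathrm E[R_n\Sigma_n^\top]$, (7) gives $\limsup_n|\mathrm{Var}(R_n)-V_\varepsilon|\le C\varepsilon$. As $\varepsilon$ is arbitrary, $\mathrm{Var}(R_n)$ has a limit $V$, and $|V-V_\varepsilon|\le C\varepsilon$.

We claim that sprinkling shifts $\Sigma_n(v)$ by a constant:

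$$
\Sigma_n(v)^*-\Sigma_n(v)\to V_\varepsilon t\quad\text{in }L^1.\tag{8}
$$

Given $\omega$, the differences $v_{bj}^*-v_{bj}$ are bounded and have a finite range of dependence. Each is non-zero with probability $O(M^{-1/2})$. The conditional variance of the left side of (8) is therefore $O(M^{-1/2})$.

For the conditional mean, expand the finitely many factors of $\rho_n$ that affect $v_{bj}$ and use (4). This gives

$$
\mathrm E[v_{bj}^*-v_{bj}\mid\omega]=M^{-1/2}\sum_{j'\in\mathcal J_n}\mathrm E[v_{bj}e_{bj'}^\top\mid\omega]\,t+O(M^{-1}),
$$

uniformly in $j$ and $\omega$. Sum over $j$ and multiply by $M^{-1/2}$. Boundary terms contribute $o(1)$, and the ergodic theorem gives (8).

Write $\approx$ for equality up to $C\varepsilon+o(1)$, uniformly in $G$, with $C$ depending only on $e$ and $t$. Using (6), (7), (8), the change of measure, and then (7) with the bound on $\|\rho_n\|_2$, we obtain

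$$
\begin{aligned}
0&\approx\mathrm E[G^*\Sigma_n(v)]\approx\mathrm E[G^*\{\Sigma_n(v)^*-Vt\}]\\
&=\mathrm E[G\{\Sigma_n(v)-Vt\}\rho_n]\approx\mathrm E[G(R_n-Vt)\rho_n].
\end{aligned}
$$

Take the supremum over $G$, then let $n\to\infty$ and $\varepsilon\to0$. ∎

*Proof of Theorem 1.* Let $\pi_n$ be the conditional law of $\Sigma_n$ given $\mathcal D_n$. Its mean converges to $\mathrm N(0,\Gamma)$, where $\Gamma=\mathrm E[ee^\top]$. The random probability measures $\pi_n$ are therefore tight. Let $\pi$ be a limit in distribution along a subsequence. Since $\mathrm E\pi=\mathrm N(0,\Gamma)$, the Laplace transform $\Psi(t)=\int e^{t^\top x}\pi(dx)$ is almost surely entire.

Fix $t\in[0,\infty)^k$ and put $\rho(x)=\exp(t^\top x-t^\top\Gamma t/2)$. Taylor expansion and the ergodic theorem give $\rho_n-\rho(\Sigma_n)\to0$ in probability. The variables $\Sigma_n$, $\rho_n$ and $\Sigma_n\rho_n$ are uniformly integrable, because $|\Sigma_n|^2$ is and $\rho_n$ is bounded in $L^2$.

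Insert a continuous, compactly supported cut-off in $\Sigma_n$, pass to the limit, and then remove the cut-off. This shows that the conditional expectations of these three variables converge, jointly with $\pi_n$, to

$$
m=\int x\,\pi(dx),\qquad\int\rho(x)\,\pi(dx),\qquad\int x\rho(x)\,\pi(dx).
$$

By (5), almost surely,

$$
\partial_t\Psi(t)=(m+Vt)\Psi(t)
$$

for all rational $t\in[0,\infty)^k$, and so throughout this orthant. Hence $\Psi(t)=\exp(t^\top m+t^\top Vt/2)$ there. Analytic continuation gives $\pi=\mathrm N(m,V)$.

The matrix $V$ does not depend on the subsequence. Thus every linear combination of the coordinates of $\Sigma_n$ is conditionally Normal. By Lemma 2 and closure, so is $\Sigma_n(u)$ for every $u\in\mathcal H_b$. By Lemma 1, so is $h^\top S_n$ for every vector $h$, with variance $v(h)$, say.

Finally, for real $t$,

$$
\mathrm Ee^{\imath th^\top S_n}=e^{-v(h)t^2/2}\,\mathrm Ee^{\imath th^\top\Delta_n}+o(1).
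$$

Since $S_n\Rightarrow\mathrm N(0,J)$, we get $h^\top\Delta_n\Rightarrow\mathrm N(0,h^\top Jh-v(h))$. Uniform integrability gives convergence of the variances, and polarisation gives the matrix $I$. ∎

### 4.4 Local asymptotic normality

Let $H$ be the cone generated by $\Theta-\theta_0$; it is $\mathbb R^p$ if $\theta_0$ is interior. We now take $s$ to be the single-site score, and require differentiability in quadratic mean:

$$
\mathrm E\int\Big(p_\theta^{1/2}-p_{\theta_0}^{1/2}-\tfrac12(\theta-\theta_0)^\top s\,p_{\theta_0}^{1/2}\Big)^2d\lambda=o(|\theta-\theta_0|^2).\tag{9}
$$

Put $\mathcal L_n(h)=L_n(\theta_0+h/\sqrt N)/L_n(\theta_0)$ and $Q_n(h)=h^\top\Delta_n-h^\top Ih/2$.

**Theorem 2.** *Under (A1)–(A3) and (9), for every $h\in H$,*

$$
\log\mathcal L_n(h)=Q_n(h)+o_P(1),\qquad\Delta_n\Rightarrow\mathrm N(0,I).
$$

*Moreover, for $h\in\mathbb R^p$, $h^\top Ih=0$ if and only if $h^\top\Delta_n=0$ almost surely for every $n$.*

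*Proof.* The complete-data expansion is obtained as in van der Vaart (1998, Theorem 7.2). Let $(1+r_i)^2$, with $r_i>-1$, be the likelihood ratio at site $i$ given $\omega$. Then $\mathrm E[r_i\mid\omega]=-\mathrm E[r_i^2\mid\omega]/2$, and (9) says that $\sqrt Nr_0\to h^\top s/2$ in $L^2$. In particular, $\mathrm E[s\mid\omega]=0$.

By the ergodic theorem, both $\sum r_i^2$ and $\sum\mathrm E[r_i^2\mid\omega]$ tend to $h^\top Jh/4$ in probability, and $\max|r_i|=o_P(1)$. Conditional independence gives $\sum(r_i-\mathrm E[r_i\mid\omega])=h^\top S_n/2+o_P(1)$. So

$$
\mathcal L_n^c:=\prod_i(1+r_i)^2=\exp(h^\top S_n-h^\top Jh/2)+o_P(1).
$$

These variables and their limit in distribution have mean one, so they are uniformly integrable. Also, $\mathcal L_n(h)=\mathrm E[\mathcal L_n^c\mid\mathcal D_n]$.

The functions $x\mapsto\min(e^{c+x},A)$ are bounded and Lipschitz uniformly in $c$. We may therefore apply Theorem 1 to $\min(\mathcal L_n^c,A)$, and then let $A\to\infty$ using tightness of $\Delta_n$. The result is

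$$
\mathcal L_n(h)=\exp\{h^\top\Delta_n+h^\top(J-I)h/2-h^\top Jh/2\}+o_P(1),
$$

which is the required expansion.

For the last assertion, suppose that $h^\top\Delta_m\ne0$ with positive probability, and let $F$ be its sign, centred. The normalised sum of the translates of $F$ inside $\Lambda_n$ has bounded variance by (2). Its covariance with $h^\top\Delta_n$ tends to $m^{d/2}\mathrm E|h^\top\Delta_m|>0$. Hence $h^\top Ih>0$. The converse is immediate. ∎

### 4.5 Estimation, standard errors and tests

To treat the global maximiser we add three conditions.

**(B1)** The function $\ell_\theta=\log p_\theta(y\mid\omega)$ is infinitely differentiable on $\Theta$. Every derivative of positive order, evaluated at $y=Y_0$, has moments of all orders under $\mathrm P_\theta$, bounded uniformly in $\theta$.

**(B2)** For every $q$, (2) holds under $\mathrm P_\theta$, uniformly in $\theta$.

**(B3)** No $\theta\ne\theta_0$ gives the field $(D_i)$ the same law as $\theta_0$, and $I$ is non-singular.

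By Taylor's formula, (B1) implies (9).

**Theorem 3.** *Assume (A1)–(A3) and (B1)–(B3). Let $\hat\theta_n$ be any measurable maximiser of $L_n$ over $\Theta$.*

*(a) We have $\sqrt N(\hat\theta_n-\theta_0)=\arg\max_HQ_n+o_P(1)$. If $\theta_0$ is interior, then $\hat\theta_n$ is asymptotically efficient and*

$$
\sqrt N(\hat\theta_n-\theta_0)\Rightarrow\mathrm N(0,I^{-1}).
$$

*(b) The observed information is consistent: $-N^{-1}\partial_\theta^2\log L_n(\hat\theta_n)\to I$ in probability.*

*(c) Consider the hypothesis that fixes $r$ coordinates at their true values, and let $H_0\subset H$ be the corresponding cone. Twice the log-likelihood ratio is $2(\max_HQ_n-\max_{H_0}Q_n)+o_P(1)$. Its limit is $\chi_r^2$ if $\theta_0$ is interior. If $r=1$ and the tested coordinate is the only one on the boundary, its limit is $\frac12\chi_0^2+\frac12\chi_1^2$.*

*(d) If $\theta_0$ is interior and the prior density is continuous and positive, then the total variation distance between the posterior of $\sqrt N(\theta-\hat\theta_n)$ and $\mathrm N(0,I^{-1})$ tends to zero in probability.*

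The boundary limit in (c) is the one found for independent data by Chernoff (1954).

*Proof.* **Derivative bounds.** On a unit cube $\mathcal Q$, any smooth function $\varphi$ satisfies

$$
\sup_{\mathcal Q}|\varphi|\le\sum_{\gamma\in\{0,1\}^p}\int_{\mathcal Q}|\partial^\gamma\varphi|.\tag{10}
$$

A rescaled version holds on $\Theta$. Together with (B1), it gives integrable envelopes for the derivatives of $p_\theta$ and of $L_n^c(\theta)=\prod_ip_\theta(Y_i\mid T_i\omega)$. We may therefore differentiate under the integrals.

Under $\mathrm P_\theta$, the first derivatives of the $\ell_{\theta,i}$ are independent and centred given $\omega$. By the Marcinkiewicz–Zygmund inequality, their sums are $O(N^{1/2})$ in every $L^q$. Sums of higher derivatives are $O(N)$. Faà di Bruno's formula now shows that $\partial^\gamma L_n^c/L_n^c$ is $O(N^{|\gamma|/2})$ in $L^2(\mathrm P_\theta)$, uniformly in $\theta$. The same holds for its conditional expectation $\partial^\gamma L_n/L_n$.

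By change of measure, Cauchy–Schwarz and (10), for $A\in\mathcal D_n$ and any unit cube $\mathcal Q\subset\sqrt N(\Theta-\theta_0)$,

$$
\mathrm E\big[1_A\|\mathcal L_n\|_{C^3(\mathcal Q)}\big]\le C\sup_{h\in\mathcal Q}\mathrm P_{\theta_0+h/\sqrt N}(A)^{1/2}.\tag{11}
$$

In particular, these norms are bounded in probability. By the Arzelà–Ascoli theorem and Theorem 2,

$$
\log\mathcal L_n-Q_n\to0\quad\text{in probability, in }C^2\text{ on bounded subsets of }H.\tag{12}
$$

**Distant parameter values.** Since $I$ is non-singular, for each $h\ne0$ there is a local statistic $F$ with $h^\top\partial_\theta\mathrm E_\theta F\ne0$ at $\theta_0$. So there are $p$ local statistics whose means have a non-singular Jacobian at $\theta_0$. By (B3), continuity and compactness, we can add finitely many more to obtain a vector $F$ with

$$
|\mathrm E_\theta F-\mathrm EF|\ge c|\theta-\theta_0|,\qquad\theta\in\Theta.
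$$

Let $\bar F_n$ be the average of its translates inside $\Lambda_n$.

Any $k\ge2$ sites with diameter $r$ split into two groups at distance at least $r/(k-1)$. A joint cumulant vanishes when the two groups are independent. Thus (B2) makes the joint cumulants of the translates of $F$ absolutely summable, and all cumulants of their sum are $O(N)$. Hence $\sqrt N(\bar F_n-\mathrm E_\theta F)$ has moments of every order under $\mathrm P_\theta$, bounded uniformly in $n$ and $\theta$.

Take $A=\{\sqrt N|\bar F_n-\mathrm EF|\le\varrho\}$. Then $\mathrm P(A^c)\le C\varrho^{-2}$. For $|h|\ge2\varrho/c$ and every $q$, we have $\mathrm P_{\theta_0+h/\sqrt N}(A)\le C_q|h|^{-q}$.

Cover $\sqrt N(\Theta-\theta_0)$ by unit cubes contained in it, with bounded overlap, and sum (11) with $q>2p$. Letting $R\to\infty$ and then $\varrho\to\infty$ gives, for each $\varepsilon>0$,

$$
\lim_{R\to\infty}\limsup_n\mathrm P\Big\{\sup_{|h|>R}\mathcal L_n(h)+\int_{|h|>R}\mathcal L_n(h)\,dh>\varepsilon\Big\}=0.\tag{13}
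$$

**Conclusions.** Since $\mathcal L_n(0)=1$, (13) makes both the restricted and the unrestricted maximisers of $\mathcal L_n$ bounded in probability. Parts (a)–(c) follow from (12) and strict concavity of $Q_n$. At an interior point the maximiser of $Q_n$ is $I^{-1}\Delta_n$, which is the expansion that characterises efficiency.

In the boundary case of (c), take $H=\{h_1\ge0\}$. The statistic is then asymptotically the squared positive part of $(I^{-1}\Delta_n)_1/\{(I^{-1})_{11}\}^{1/2}$, which has a standard Normal limit.

Finally, (12) and (13) give $\mathcal L_n-e^{Q_n}\to0$ in $L^1(dh)$, in probability. Multiplying by the prior and normalising proves (d). ∎

## 5 Case-studies

### 5.1 Matérn fields driven by NIG noise

We return to (1). Write $\mathrm{NIG}(\mu,\eta)$ for the law of $\mu(V-1)+\sqrt VZ^*$, where $Z^*$ is standard Normal and $V$ is an independent inverse Gaussian variable with mean one and variance $\eta$. Here $\eta=1/\nu$ in the notation of Asar et al. (2018), and $\eta=0$ gives the Normal distribution.

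Let the $Z_i$ be $\mathrm{NIG}(0,\eta_Z)$. The design variables $a_i=(z_i,t_i-i)$ are independent and identically distributed, with $z_i$ bounded, $\mathrm E[z_iz_i^\top]$ non-singular and $t_i-i\in[0,1)^d$. This permits both regular and irregular sampling. The design, the errors and the driving noise are mutually independent. The latent field is

$$
W(t)=\tau\int g(t,x)\,L(dx),\qquad g(t,x)=\frac1{\Gamma(\alpha/2)}\int_0^\infty u^{\alpha/2-1}e^{-\kappa^2u}P_u(t,x)\,du,\tag{14}
$$

with $\alpha$ known. We consider two versions.

- In the *continuous* model, $P_u$ is the heat kernel on $\mathbb R^d$ and $\alpha\ge d$. The noise $L$ is a homogeneous Lévy noise that gives the unit cube an $\mathrm{NIG}(\mu,\eta_W)$ mass.
- In the *discretised* model, $P_u$ is the heat kernel of the nearest-neighbour Laplacian on $\mathbb Z^d$, interpolated multilinearly in $t$, and $\alpha>0$. The noise $L$ puts independent $\mathrm{NIG}(\mu,\eta_W)$ masses on $\mathbb Z^d$.

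The continuous model with $d=\alpha=1$ has the exponential covariance that Asar et al. (2018) used for their cystic fibrosis data. The case $d=\alpha=2$ is a standard spatial model.

Let $\theta=(\beta,\sigma,\eta_Z,\kappa,\tau,\mu,\eta_W)$ range over any compact rectangle on which $\sigma,\kappa,\tau,\eta_W>0$ and $\eta_Z\ge0$. In the discretised model we may instead fix $\mu=0$ and allow $\eta_W\ge0$. Fixing $\mu$ is needed in that case because it is not identified when $\eta_W=0$.

**Theorem 4.** *In both models, in every dimension, all the assumptions of Theorem 3 hold at every $\theta_0\in\Theta$.*

*In particular, suppose that the remaining parameters are interior. Then the likelihood ratio statistic for Gaussian errors, $\eta_Z=0$, has null limit $\frac12\chi_0^2+\frac12\chi_1^2$. The same holds for the hypothesis of a Gaussian process, $\eta_W=0$, in the symmetric discretised model.*

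*Proof.* Appendix B constructs $\omega$ and verifies (A1), (B1) and (B2). Propositions 1 and 2 give (A2) and (A3). We establish (B3) from the cumulants of the outcomes given the design.

The second, third and fourth cumulants of $\tau$ times an $\mathrm{NIG}(\mu,\eta)$ variable are

$$
c_2=\tau^2(1+\mu^2\eta),\qquad c_3=3\tau\mu\eta\,c_2,\qquad c_4=3\tau^2\eta(1+5\mu^2\eta)\,c_2.
$$

Put $\gamma_1=c_3/c_2^{3/2}$ and $\gamma_2=c_4/c_2^2$. Then

$$
\eta=\frac{\gamma_2}3-\frac{4\gamma_1^2}9,\qquad\frac{\mu}{(1+\mu^2\eta)^{1/2}}=\frac{\gamma_1}{3\eta},
$$

where the second equation is omitted if $\mu$ is fixed. So $(\tau,\mu,\eta_W)$ is a smooth function of $(c_2,c_3,c_4)$.

The conditional mean determines $\beta$. For $j\ne0$, the semigroup property gives

$$
\mathrm{Cov}(Y_0,Y_j\mid a)=c_2C_\kappa(j),\qquad C_\kappa(j)=\frac1{\Gamma(\alpha)}\int_0^\infty u^{\alpha-1}e^{-\kappa^2u}P_u(t_0,t_j)\,du,
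$$

where the lattice kernel is interpolated in both arguments.

Let $j\to\infty$ along a coordinate axis. The contribution of any bounded range of $u$ to this integral decays faster than exponentially in $|j|$. The range $[|j|,|j|+1]$ contributes at least $e^{-C|j|}$. The mean of $u$ under the normalised integrand therefore diverges, which is to say that

$$
\partial_\kappa\log C_\kappa(j)\to-\infty\quad\text{uniformly in }\kappa.\tag{15}
$$

Two different values of $\kappa$ cannot then give proportional covariances, so $\kappa$ and $c_2$ are determined.

For $j\ne0$, the conditional joint cumulants of $(Y_0,Y_0,Y_j)$ and $(Y_0,Y_0,Y_j,Y_j)$ do not involve the errors. Since $g>0$, they are $c_3$ and $c_4$ multiplied by strictly positive quantities that depend only on $\kappa$ and the design. They determine $c_3$ and $c_4$. After subtracting the contributions of $W$, the second and fourth conditional cumulants of $Y_0$ give $\sigma^2$ and $3\sigma^4\eta_Z$. Thus $\theta$ is identified.

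If $h^\top Ih=0$, Theorem 2 shows that the score of every finite window vanishes in direction $h$. All of these conditional cumulants then have zero derivative in that direction. The mean gives a zero derivative for $\beta$, and (15) gives zero derivatives for $\kappa$ and $c_2$. The remaining steps give the same for $c_3,c_4,\sigma$ and $\eta_Z$. Hence $h=0$. ∎

### 5.2 A model with a hidden symmetry

Our second example adapts the construction of Blackwell (1957) and Rebeschini and van Handel (2015). Let $\omega=(\epsilon_i)$ consist of independent uniform signs. Let $a_i$ record the products of $\epsilon_i$ with each of its nearest neighbours, and let

$$
Y_i\mid\omega\sim\mathrm N\big(\theta(1+\epsilon_i),1\big),\qquad\theta\in[-1,1].
$$

The design determines the signs in $\Lambda_n$ up to a global flip. At $\theta_0=0$, averaging over this flip gives

$$
\log\mathcal L_n(h)=hA_n-h^2+\log\cosh(hB_n)+o_P(1),
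$$

where $A_n=N^{-1/2}\sum Y_i$ and $B_n=N^{-1/2}\sum\epsilon_iY_i$ are asymptotically independent standard Normal variables. The log-likelihood is not asymptotically quadratic. The expected information per site is one, whereas the observed information per site at zero has the random limit $2-\chi_1^2$.

The model is smooth, identifiable and finitely dependent, and it satisfies every assumption of Theorem 3 except (A3). If we append $\epsilon_i$ to the predictor, as a coordinate that $f$ ignores, then (A3) holds and only (A2) fails. So neither assumption can be removed.

For $\theta_0\ne0$ the original predictor determines the signs, and Theorem 3 applies. The failure occurs at exactly one parameter value, which is also the natural null hypothesis.

## 6 Discussion

For the models of Section 5.1, maximum likelihood estimates, standard errors based on Louis's identity, and likelihood ratio tests have their usual large-sample interpretation from a single realisation. Departures from Gaussianity in the process and in the errors can be estimated jointly at rate $\sqrt N$.

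Asar et al. (2018) required closure under convolution so that the driving noise could be discretised consistently. Proposition 2 shows that the same structure has an inferential benefit, since it excludes hidden symmetries. The proposition applies equally to sums of independent fields and to multivariate fields. Proposition 1 allows count outcomes. For such extensions, only the unconditional mixing, moment and identifiability conditions remain to be checked.

The results have several limitations. They give no rate for the Normal approximation, and they concern the exact maximiser rather than the output of a particular algorithm. Stationarity excludes integrated random walks, and we do not treat a growing number of subjects each with growing follow-up. A binary outcome with a continuous predictor does not satisfy (A2). Whether the conclusions hold at every parameter value for binary outcomes driven by a non-Gaussian Lévy field is a question that our argument leaves open.

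## Appendices

### A Proof of Proposition 1

By the Hahn–Banach theorem, it suffices to show that a finite signed measure $\gamma$ annihilating the functions in (A2) is zero. Put $\tilde\gamma(dx)=\gamma(dx)/w_K(x)$.

In the additive cases, write $f$ for the noise density and take $K=[-k,k]$. The tails of each density show that $\bar c/w_K\in C_0$ for all bounded, compactly supported $c$. Fubini's theorem and continuity then give $f*\tilde\gamma=0$.

*Normal noise.* If the variance is $\sigma^2$, the measure $e^{-x^2/(2\sigma^2)}\tilde\gamma(dx)$ has a Laplace transform that converges everywhere and vanishes. Hence $\gamma=0$.

*NIG noise.* For some $r,\delta>0$,

$$
f(x)\asymp(1+|x|)^{-3/2}e^{-r|x|},\qquad\hat f(t)=\exp\{\delta r-\delta(r^2+t^2)^{1/2}\}.
$$

So $\int e^{-3r|x|/4}\,|\tilde\gamma|(dx)<\infty$. Let $\phi$ be the standard Normal density. The ratio $\hat\phi/\hat f$ is analytic and rapidly decreasing in the strip $|\mathrm{Im}\,t|<r$. Shifting the contour of integration shows that $\phi=m*f$ with $|m(x)|\le Ce^{-3r|x|/4}$. Fubini's theorem gives $\phi*\tilde\gamma=m*(f*\tilde\gamma)=0$, and we conclude as in the Normal case.

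*Student noise.* With $\nu>1$ degrees of freedom, put $v(x)=(1+|x|)^{(\nu+1)/2}$. Then $1/w_K\le Cv$ and $fv$ is integrable. The transform $\hat f$ is positive, because $f$ is a Normal variance mixture. Beurling (1938) extended Wiener's theorem to polynomial weights: the translates of such an $f$ span a dense subspace of $L^1(v\,dx)$.

For continuous, compactly supported $\varphi$, the function $\varphi*\tilde\gamma$ is bounded by $Cv$ and annihilates these translates. It therefore vanishes, and $\gamma=0$.

*Poisson outcomes.* Let $m=m(x)$ be the mean and take $K=\{0,\dots,k\}$. Then $w_K\ge c\min(1,m^{k/2})e^{-m/2}$, so $f(y\mid\cdot)/w_K\in C_0$ for every $y>k$. The signed measure $m^{k+1}e^{-m}\tilde\gamma(dx)$ is finite and has an exponential moment in $m$. All of its moments in $m$ vanish, so it is zero. ∎

### B Regularity of the NIG models

#### B.1 Densities

We show that the NIG densities $f_\theta$ used in Section 5.1 have two properties, uniformly on $\Theta$.

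1. Every derivative of $\log f_\theta(x)$ in $(\theta,x)$ is bounded by a polynomial in $|x|$.
2. For large $|x|$, $\mathrm{sign}(x)\,\partial_x\log f_\theta(x)\le-c<0$.

The modified Bessel function satisfies $K_1(x)=\{\pi/(2x)\}^{1/2}e^{-x}A(1/x)$, where

$$
A(u)=\frac2{\sqrt\pi}\int_0^\infty e^{-t}t^{1/2}(1+tu/2)^{1/2}\,dt
$$

is smooth, increasing and at least one on $[0,\infty)$. For $\eta>0$, put $y=x+\mu$, $\delta=\eta^{-1/2}$ and $r=(\delta^2+\mu^2)^{1/2}$. The NIG density is

$$
f_\theta(x)=\frac{r\delta\,e^{\delta^2+\mu y}}{\pi(\delta^2+y^2)^{1/2}}\,K_1\big(r(\delta^2+y^2)^{1/2}\big).
$$

Both properties follow when $\eta$ is bounded away from zero, since $r>|\mu|$.

When $\mu=0$, putting $R=(1+\eta x^2)^{1/2}$ gives

$$
f_\theta(x)=(2\pi)^{-1/2}R^{-3/2}\exp\{-x^2/(1+R)\}\,A(\eta/R).
$$

This expression is smooth up to $\eta=0$, and the first property follows because $R\ge1$. The second follows from $\partial_x\log f_\theta(x)\le-x/R$ for $x>0$.

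#### B.2 Non-centred representations

We have $\ell_\theta=\log f_{\eta_Z}(\{y-z_0^\top\beta-W(t_0)\}/\sigma)-\log\sigma$. By the first property above, (B1) holds if $W(t_0)$ can be written as a smooth function of $\theta$, for fixed $\omega$, whose derivatives have uniformly bounded moments of every order.

*Discretised model.* Let $\omega$ consist of the design and independent uniform variables $U_j$. Set $\xi_j(\theta)=F_\theta^{-1}(U_j)$, where $F_\theta$ is the NIG distribution function. At $\theta_0$ this is a one-to-one change of variables, so Proposition 2(i) applies.

Differentiation gives $\partial_\theta\xi_j=v_\theta(\xi_j)$, where, for $x\ge0$,

$$
v_\theta(x)=-\frac{\partial_\theta F_\theta(x)}{f_\theta(x)}=\int_0^\infty\partial_\theta\log f_\theta(x+u)\,\frac{f_\theta(x+u)}{f_\theta(x)}\,du.
$$

The density ratio is at most $Ce^{-cu}$ by the second property. With the first property, and the corresponding formula for $x\le0$, this bounds every derivative of $v_\theta$ by a polynomial. Each derivative of $\xi_j(\theta)$ is therefore bounded by a polynomial in $|\xi_j(\theta)|$. By (10), its supremum over $\Theta$ has all moments. The kernel (14) and its $\kappa$-derivatives have summable envelopes, so the same conclusion holds for $W(t_0)$.

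*Continuous model.* The inverse Gaussian Lévy measure is

$$
\Pi_\eta(dv)=(2\pi\eta)^{-1/2}v^{-3/2}e^{-v/(2\eta)}\,dv.
$$

Let $\varphi$ be the inverse of $v\mapsto\Pi_1(v,\infty)$. Then $v_\eta(r)=\eta\varphi(\eta r)$ carries Lebesgue measure on $(0,\infty)$ to $\Pi_\eta$.

Let $\omega$ consist of the design and a Poisson process of points $(x,r,z)$ with intensity $dx\,dr\,\phi(z)dz$. Then $W(t)$ is the compensated Poisson integral of

$$
\tau g(t,x)\big\{\mu v_\eta(r)+v_\eta(r)^{1/2}z\big\},\qquad\eta=\eta_W.\tag{16}
$$

The function $w(y)=\log\varphi(e^y)$ satisfies

$$
w'=-\int_0^\infty(1+u)^{-3/2}\exp(-ue^w/2)\,du.
$$

The right side and all its derivatives in $w$ are bounded. Hence all derivatives of $w$ of positive order are bounded. It follows that each $\theta$-derivative of the braces in (16) is at most $C(v_\eta+v_\eta^{1/2}|z|)$. This bound has uniformly bounded $L^q$ norm for each $q\ge2$.

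Also, $\|P_u(t,\cdot)\|_q=Cu^{-d(1-1/q)/2}$. Since $\alpha\ge d$, the kernel $g(t,\cdot)$ and its $\kappa$-derivatives belong to every $L^q$ with $2\le q<\infty$.

For $q\ge2$, the inequality of Kunita (2004) bounds the $L^q$ norm of the compensated integral of a function $h$ by $C_q(\|h\|_2+\|h\|_q)$. Thus $\theta\mapsto W(t_0)$ is infinitely differentiable in every $L^q$. By Sobolev embedding it has an almost surely smooth version with the required moments.

#### B.3 Mixing

In both representations, $\omega$ is independent and identically distributed over unit cells. This gives the first part of (A1).

Let $X_i^{(r)}$ be the predictor computed from the driving noise within distance $r/3$ of $i$. Heat kernel tail bounds and the factor $e^{-\kappa^2u}$ in (14) give $\|X_i-X_i^{(r)}\|_2\le C_qr^{-q}$ for every $q$, uniformly in $\theta$.

The derivative of the error density has uniformly bounded $L^1$ norm. Replacing $X_i$ by $X_i^{(r)}$ on $A\cup A'$ therefore changes the law of $D_{A\cup A'}$ by at most $C_q(|A|+|A'|)r^{-q}$ in total variation. When $r=\mathrm{dist}(A,A')$, the modified data on $A$ and on $A'$ are independent. This proves (2) and (B2).
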